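\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\E{\mathbb{E}}
\renewcommand\P{\mathbb{P}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\D{\mathbb{D}}
\newcommand\K{\mathbb{K}}
\newcommand\eps{\varepsilon}
\newcommand\cP{\mathcal{P}}
\newcommand\cS{\mathcal{S}}
\newcommand\cD{\mathcal{D}}
\newcommand\cL{\mathcal{L}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\osc{\operatorname{osc}}
\newcommand\codim{\operatorname{codim}}
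\newcommand\tr{\operatorname{tr}}
\newcommand\Span{\operatorname{span}}

\begin{document}

\title[Pointwise convergence for $\F_p^\omega$-systems]{Pointwise convergence of multiple ergodic averages for $\F_p^\omega$-systems, and a dimension-free fluctuation bound in $\F_p^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that in every measure-preserving $\F_p^\omega$-system the averages $\E_{h \in \Phi_n} f_1(T^h x) \cdots f_k(T^{kh} x)$ converge almost everywhere along any increasing sequence of finite subgroups $\Phi_n$, for every length $k$ and every prime $p>k$ with $p \geq 2k-3$. Thus the Host--Kra factor is characteristic for these averages in the pointwise sense. This follows from a stronger finitary statement: for functions on $\F_p^N$ bounded by $1$, the averages along a flag of subspaces have at most quasipolynomially many (in $1/\eps$) fluctuations of size $\eps$ outside a set of density $\eps$, however large $N$ is. The proof combines the quantitative inverse theorem for the Gowers norms with an inverse theorem for sparse level sets, a generic rank that decreases along the flag, and a sampling argument from the theory of locally decodable codes.
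\end{abstract}

\subjclass[2020]{Primary 37A30, 11B30; Secondary 37A15, 28D15.}

\maketitle

\section{Introduction}

Fix a prime $p$, an integer $k \geq 2$, and distinct non-zero elements $c_1,\dots,c_k$ of $\F_p$ (so that $p>k$); the model case is $c_i=i$. Write $\F_p^\omega$ for the direct sum of countably many copies of $\F_p$. By an \emph{$\F_p^\omega$-system} we mean a countably generated probability space $(X,\mu)$ on which $\F_p^\omega$ acts by measure-preserving maps $T^h$. Given finite subgroups $\Phi_1 \leq \Phi_2 \leq \dots$ of $\F_p^\omega$, such as $\Phi_n = \F_p^n$, we study the multiple ergodic averages
\begin{equation}\label{avg}
\E_{h \in \Phi_n} f_1(T^{c_1h} x) \cdots f_k(T^{c_kh} x).
\end{equation}

These averages are one of the main motivations for the structure theory of $\F_p^\omega$-systems. Bergelson, Tao, and Ziegler \cite{btz}, \cite{btz2} showed that their behaviour in $L^2(X)$ is governed by the Host--Kra factor $Z_{k-1}$, described that factor by means of polynomials, and computed the limit. Jamneshan, Shalom, and Tao \cite{jst} later found that the description of Host--Kra factors by polynomials of the expected degree can fail in low characteristic, and that the phases supplied by the finitary inverse theorem need not be measurable in the system. All of this concerns averages over $x$. The present paper is about individual orbits: does \eqref{avg} converge for almost every $x$?

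For $\Z$-actions this is a well-known question of Furstenberg; see the surveys \cite{kuca}, \cite{mirek}. Bourgain \cite{bourgain} settled the case $k=2$. For $k \geq 3$, the results in the literature assume that the system is of a special type: a $K$-system \cite{dl}, weakly mixing with a spectral condition \cite{assani}, distal \cite{hsy}, or, most recently, mixing \cite{oai-mixing}. The related trilinear Hilbert transform is treated in \cite{oai-tht}. Polynomial iterates of distinct degrees, for which Fourier analysis suffices, are handled in \cite{kmpww}. In positive characteristic, Kova\v{c} \cite{kovac} proved quantitative norm convergence of double averages, and L\^e and Lott \cite{le-lott} proved a pointwise polynomial ergodic theorem for one function. We know of no earlier pointwise result for \eqref{avg} with $k \geq 3$ that applies to arbitrary systems. Our main result is the following.

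\begin{theorem}[Pointwise convergence]\label{main}
Suppose that $p \geq 2k-3$. Let $X$ be an $\F_p^\omega$-system, let $\Phi_1 \leq \Phi_2 \leq \dots$ be finite subgroups of $\F_p^\omega$, and let $f_1,\dots,f_k \in L^k(X)$. Then the averages \eqref{avg} converge for almost every $x \in X$.
\end{theorem}

Since $p>k$, the hypothesis $p \geq 2k-3$ is automatic when $k \leq 5$. If the $\Phi_n$ exhaust $\F_p^\omega$ then they form a F{\o}lner sequence, and for bounded $f_i$ the pointwise limit has to agree with the norm limit. Hence \cite[Theorem 1.6]{btz2} gives

\begin{corollary}[The Host--Kra factor is pointwise characteristic]
In Theorem \ref{main}, assume also that $X$ is ergodic, that $\bigcup_n \Phi_n = \F_p^\omega$, and that the $f_i$ are bounded. If $\E(f_i|Z_{k-1})=0$ for some $i$, then \eqref{avg} tends to zero almost everywhere.
\end{corollary}

We deduce Theorem \ref{main} from a finitary estimate. Let $V = \F_p^N$, and let
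$$\{0\} = V_0 < V_1 < \dots < V_N = V$$
be a flag of subspaces with $\dim V_n = n$. For a tuple $f = (f_1,\dots,f_k)$ of functions from $V$ to the unit disk $\D$, put
$$ A_n(f)(x) \coloneqq \E_{h \in V_n} \prod_{i=1}^k f_i(x+c_ih). $$
The \emph{number of $\eps$-fluctuations} of a sequence $(z_n)$ is the supremum of those $K$ for which there are indices $n_1 < n'_1 \leq n_2 < n'_2 \leq \dots \leq n_K < n'_K$ with $|z_{n_j} - z_{n'_j}| > \eps$ for all $j$.

\begin{theorem}[Dimension-free fluctuation bound]\label{fluct}
Suppose that $p \geq 2k-3$. There is a constant $C$, depending only on $p$, with the following property. Let $0 < \eps \leq 1/2$, let $N \geq 1$, and let $f_1,\dots,f_k \colon \F_p^N \to \D$. Then for all $x$ outside a set of density at most $\eps$, the number of $\eps$-fluctuations of $(A_n(f)(x))_{0 \leq n \leq N}$ is at most
$$ \exp\left(C \log^C(2/\eps)\right). $$
If $k \leq 3$, this bound can be replaced by $\eps^{-C}$.
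\end{theorem}

The indices at which the fluctuations occur may depend on $x$. The one deep result that we import is the inverse theorem for the Gowers norms, in a quantitative form due to Mili\'cevi\'c. Here and below $e_p(a) \coloneqq e^{2\pi i a/p}$.

\begin{theorem}[Quantitative inverse theorem \cite{milicevic}]\label{inverse}
Let $1 \leq s \leq p$ and $0 < \delta \leq 1/2$. If $f \colon \F_p^n \to \D$ obeys $\|f\|_{U^s} \geq \delta$, then there is a polynomial $P \colon \F_p^n \to \F_p$ of degree at most $s-1$ with
$$ |\E_x f(x) e_p(-P(x))| \geq \exp\left(-O_p(\log^{O_p(1)}(2/\delta))\right). $$
For $s \leq 3$ and $p$ odd, the right-hand side can be replaced by $\delta^{O_p(1)}$ \cite{ggmt}.
\end{theorem}

The earlier iterated exponential bound of Gowers and Mili\'cevi\'c \cite{gm} is already enough for Theorem \ref{main}; see Remark \ref{weaker}.

\begin{remark}[What is not proved]
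We use Theorem \ref{inverse} with $s = 2k-3$, and this is the reason for the hypothesis on $p$. The range $k < p < 2k-3$, which is empty for $k \leq 5$, is not covered. The qualitative low characteristic inverse theorem \cite{tz} does not fill this gap, as our argument needs an explicit bound. We also make no claim about F{\o}lner sequences that do not consist of subgroups.
\end{remark}

\subsection{Overview of proof}

If one of the $f_i$ is Gowers uniform at scale $V_n$, then $A_n(f)$ is small outside an exceptional set of small density. The difficulty is that there are unboundedly many scales, and their exceptional sets could be disjoint. We therefore have to understand why an average can be large on a very sparse set, say of density $e^{-q}$. The next example shows what to expect.

\begin{example}\label{ex}
Let $k=3$ and $V = H \times W$, and choose non-zero $a_1,a_2,a_3 \in \F_p$ with $\sum_i a_i = \sum_i a_ic_i = 0$. Let $\xi \colon H \to W^*$ be an arbitrary function, and set $f_i(y,w) \coloneqq e_p(a_i\, \xi(y/c_i)(w))$. Then $A_N(f) = 1$ on $\{0\} \times W$. Each $f_i$ is a linear phase on every coset of $W$, but the frequencies on different cosets are unrelated.
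\end{example}

The proof has four steps.

In Section \ref{sparse-sec} we show that Example \ref{ex} is typical. If an average exceeds $\eps$ on a set of density $e^{-q}$, then each function correlates with a phase that is polynomial on every coset of a subspace $W$. The codimension of $W$ is polynomial in $q$, and the correlation does not depend on $q$ at all. The main tool is a trace estimate for sums of translations and modulations.

In Section \ref{poly-sec} we study averages of functions of a few polynomials. Such an average can change appreciably between $V_n$ and $V_{n-1}$ only if the linear form defining $V_{n-1}$ lies in the span of the gradients of these polynomials at generic points. Each time this happens, a certain rank drops. As a result, the number of scales at which \emph{any} average formed from a few members of a large family of polynomials can change is linear in the size of the family.

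A piecewise polynomial function involves exponentially many polynomials, so this count cannot be applied directly. In Section \ref{stop-sec} we apply it to a random sample of the cosets of $W$. The sample is sparse, yet contains progressions issuing from many different base points. This shows that most base points see their changes at a common short list of scales. The sampling is that of Katz and Trevisan \cite{kt} in their lower bound for locally decodable codes; for other links between such codes and multiple averages, see \cite{bl}.

In Section \ref{final-sec} these steps produce, for each $l$, an approximation to $A_n(f)$ with error $2^{-l}$. At any one scale it fails with probability at most $\exp(-2^l)$, and it changes at only $\exp(l^{O(1)})$ stopping times. Consecutive approximations can then be compared by a union bound, and the errors are summable in $l$. As with the non-measurable phases in \cite{jst}, the polynomials we use live only on finite pieces of orbits. Only the final inequality is transferred to $X$ (Appendix \ref{transfer-app}).

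Several other ideas are borrowed. The use of spread families in Section \ref{sparse-sec} is inspired by \cite{alwz} and \cite{km}. Lemma \ref{gradient} is built on the sampling argument of Bogdanov and Viola \cite{bv}. The passage from rational points to codimension is familiar from the theory of tensor rank \cite{cm}. The decomposition by stopping times follows the pattern of time-frequency analysis \cite{lt}, and Tao \cite{tao} used the inverse theorem to obtain cancellation between scales in the multilinear Hilbert transform.

\subsection{Notation}

Implied constants depend only on $p$ and on any indicated subscripts; for given $p$ there are only finitely many choices of $k,c_1,\dots,c_k$. Vector spaces are finite-dimensional over $\F_p$ unless stated otherwise, and $\E,\P$ refer to uniform measure. A \emph{polynomial} always takes values in $\F_p$ and has degree less than $p$. It thus determines a unique formal polynomial of degree less than $p$, and has a differential $\nabla R(z)$ at each point $z$, which is a linear form.

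For $f \colon V \to \C$ we write $T^hf(x) \coloneqq f(x+h)$, $\Delta_h f \coloneqq (T^hf) \overline f$, and $\widehat f(\xi) \coloneqq \E_x f(x) e_p(-\xi(x))$ for $\xi \in V^*$. If $h = (h_1,\dots,h_j)$, then $\Delta_h \coloneqq \Delta_{h_1} \cdots \Delta_{h_j}$. For subspaces $H_1,\dots,H_j$ of $V$ and $f \colon V \to \D$, define
$$ [f]_{H_1,\dots,H_j} \coloneqq \E_{h \in H_1 \times \dots \times H_j} \E_{x \in V} \Delta_h f(x). $$
This is symmetric in the $H_i$. Since $[g]_H = \sum_{\xi \in H^\perp} |\widehat g(\xi)|^2$, it lies in $[0,1]$, and it does not decrease when some $H_i$ is replaced by a smaller subspace. When all the $H_i$ equal $W$ we write $[f]_{W;j}$; this is the average of $\|f(y+\cdot)\|_{U^j(W)}^{2^j}$ over $y \in V$.

\section{An inverse theorem for sparse level sets}\label{sparse-sec}

In this section $V$ is a vector space without a flag, and we write
$$A(f_1,\dots,f_r)(x) \coloneqq \E_{h \in V} \prod_{i=1}^r f_i(x+c_ih)$$
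for $1 \leq r \leq k$. The following result does not need the hypothesis $p \geq 2k-3$.

\begin{theorem}[Sparse level sets force local structure]\label{sparse}
Let $q \geq 2$ and $0 < \eps \leq 1/2$, and let $f_1,\dots,f_k \colon V \to \D$ obey
\begin{equation}\label{level}
\P_x\left( |A(f_1,\dots,f_k)(x)| \geq \eps \right) \geq e^{-q}.
\end{equation}
Then for each $i$ there is a subspace $W$ of codimension at most $(q/\eps)^{O(1)}$ with $[f_i]_{W;2k-3} \geq \eps^{O(1)}$.
\end{theorem}

We start with a standard consequence of Chang's lemma.

\begin{lemma}[From sparse sets to subspaces]\label{chang}
Let $F(t) = \sum_{\xi \in V^*} a_\xi e_p(\xi(t))$ with $a_\xi \geq 0$ and $\sum_\xi a_\xi \leq 1$. Suppose that $|\E_{t \in E} F(t)| \geq \delta > 0$ for a set $E$ of density at least $e^{-q}$, where $q \geq 1$. Then $\E_{t \in W} F(t) \geq \delta/2$ for some subspace $W$ of codimension $O(q/\delta^2)$.
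\end{lemma}

\begin{proof}
By Chang's lemma \cite{chang}, the $\xi$ with $|\E_{t \in E} e_p(\xi(t))| \geq \delta/2$ span a space $U$ of dimension $O(q/\delta^2)$. The frequencies outside $U$ contribute at most $\delta/2$ to $|\E_{t \in E} F(t)|$, so $\sum_{\xi \in U} a_\xi \geq \delta/2$. Take $W = U^\perp$.
\end{proof}

The next lemma is the heart of this section. It removes a family of constraints of low codimension, provided that they are in general position.

\begin{lemma}[Spread constraints can be removed]\label{spread}
Let $j,d,m \geq 1$ be integers, and let $E \subset V$ have density at least $2^{-m} p^{jd}$. For each $t \in E$ let $W_t$ be a subspace of codimension at most $d$, and put $U_t \coloneqq W_t^\perp$. Assume that
\begin{equation}\label{spread-eq}
\E_{t \in E} |U_t \cap U'|^j \leq 2
\end{equation}
for every subspace $U' \leq V^*$ of dimension at most $2md$. Then for all $u,v \colon V \to \D$,
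$$ \E_{t \in E} [u T^t v]_{V;j+1} \geq \left( \tfrac14 \E_{t \in E} [u T^t v]_{W_t;j} \right)^{3^j}. $$
\end{lemma}

\begin{proof}
Let $0 \leq b \leq j-1$. We first claim that
\begin{equation}\label{l1}
\E_{t \in E} \E_{h \in W_t^b} \sum_{\xi \in \eta(t,h) + U_t} \left| \widehat{u_h T^t v_h}(\xi) \right| \leq 4
\end{equation}
for any functions $u_h,v_h \colon V \to \D$ indexed by $h \in V^b$ and any choice of $\eta(t,h) \in V^*$.

Put $\omega_t(h) \coloneqq |U_t|^b 1_{h \in W_t^b}$, and let $S_{t,\xi}$ be the unitary operator $S_{t,\xi} g(x) \coloneqq e_p(-\xi(x)) g(x+t)$ on $L^2(V)$. For suitable unimodular numbers $\theta(t,h,\xi)$, the left-hand side of \eqref{l1} equals $\E_{h \in V^b} \E_x u_h(x) (M_h v_h)(x)$, where
$$ M_h \coloneqq \E_{t \in E}\, \omega_t(h) \sum_{\xi \in \eta(t,h)+U_t} \theta(t,h,\xi) S_{t,\xi}. $$
It therefore suffices to bound the operator norms by $\E_h \|M_h\|^{2m} \leq 4^{2m}$.

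Up to unimodular scalars we have $S_{t,\xi} S_{t',\xi'} = S_{t+t',\xi+\xi'}$ and $S_{t,\xi}^* = S_{-t,-\xi}$, while $\tr S_{t,\xi} = |V| 1_{t=0} 1_{\xi=0}$. Given $t_1,\dots,t_{2m} \in E$, the number of solutions of $\sum_i (-1)^i \xi_i = 0$ with each $\xi_i$ in a prescribed coset of $U_{t_i}$ is at most
$$ \Pi \coloneqq \frac{\prod_i |U_{t_i}|}{|U_{t_1} + \dots + U_{t_{2m}}|} = \prod_{i=1}^{2m} |U_{t_i} \cap (U_{t_1} + \dots + U_{t_{i-1}})|. $$
Also $\E_h \prod_i \omega_{t_i}(h) = \Pi^b$. Expanding the trace, we obtain
$$ \E_h \|M_h\|^{2m} \leq \E_h \tr (M_h M_h^*)^m \leq |V|\, \E_{t_1,\dots,t_{2m} \in E} 1_{\sum_i (-1)^i t_i = 0}\, \Pi^j. $$
The last factor of $\Pi^j$ is at most $p^{jd}$, and at most one value of $t_{2m}$ satisfies the constraint. We then average over $t_{2m-1},\dots,t_1$ in turn using \eqref{spread-eq}. This gives the bound $(|V|/|E|) p^{jd} 2^{2m-1} \leq 2^{3m}$, and \eqref{l1} follows.

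Now let $N(a,b)$ be the average over $t \in E$ of $[uT^tv]_{V,\dots,V,W_t,\dots,W_t}$, with $a$ copies of $V$ and $b$ copies of $W_t$. For $\psi \colon V \to \D$, let $Y$ be a coset of $U_t$ that maximizes $\sum_{\xi \in Y} |\widehat \psi(\xi)|^2$. We have
$$ [\psi]_{W_t} = \sum_{\xi \in U_t} |\widehat\psi(\xi)|^2, \qquad [\psi]_{V,W_t} = \sum_{Y' \in V^*/U_t} \Big( \sum_{\xi \in Y'} |\widehat\psi(\xi)|^2 \Big)^2. $$
By the Plancherel identity and H\"older's inequality, both quantities are at most
$$ \sum_{\xi \in Y} |\widehat\psi(\xi)|^2 \leq \Big( \sum_{\xi \in Y} |\widehat\psi(\xi)| \Big)^{2/3} [\psi]_{V,V}^{1/3}. $$
Let $a \geq 1$ and $1 \leq b \leq j$. Apply this with
$$\psi = \Delta_g \Delta_h (uT^tv) = (\Delta_g\Delta_h u)\, T^t (\Delta_g\Delta_h v), \qquad g \in V^{a-1},\ h \in W_t^{b-1}.$$
Averaging, and using H\"older's inequality together with \eqref{l1} for each fixed $g$, we get
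$$N(a,b) \leq 4^{2/3} N(a+1,b-1)^{1/3}.$$
The same argument with no $g$ gives $N(0,j) \leq 4^{2/3} N(2,j-1)^{1/3}$. Thus at each of the $j$ steps
$$ (0,j) \to (2,j-1) \to (3,j-2) \to \dots \to (j+1,0), $$
the new value of $N/4$ is at least the cube of the old one. The claim follows.
\end{proof}

\begin{proposition}[Eliminating a shift]\label{shift}
Let $j \geq 1$, $q \geq 2$, $0 < \delta \leq 1/2$, and $f \colon V \to \D$. Suppose that for each $t$ in a set $E$ of density at least $e^{-q}$ there is a subspace $W_t$ of codimension at most $q$ with $[\Delta_t f]_{W_t;j} \geq \delta$. Then $[f]_{W;j+2} \geq \delta^{O_j(1)}$ for some subspace $W$ of codimension at most $(q/\delta)^{O_j(1)}$.
\end{proposition}

\begin{proof}
We may take $q$ to be an integer. Put $\Lambda \coloneqq 2p^j$. Let $m = O_j(q)$ be an integer with $2^{-m}p^{jq} \leq e^{-q}\Lambda^{-q}$, and put $L \coloneqq 2mq$. Call a triple $(a,W,z)$ \emph{admissible} if $0 \leq a \leq q$ is an integer, $W$ is a subspace of codimension at most $(q-a)L$, and the set
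$$ E' \coloneqq \{ t \in E \cap (z+W) : \dim W/(W \cap W_t) \leq a \} $$
has density at least $e^{-q}\Lambda^{a-q}$ in $z+W$. The triple $(q,V,0)$ is admissible. Fix an admissible triple with $a$ minimal, and for $t \in E'$ let $U_t \leq W^*$ be the annihilator of $W \cap W_t$.

Let $U' \leq W^*$ have dimension at most $L$, and let $W' \leq W$ be its annihilator. Then
$$ \dim W'/(W' \cap W_t) = \dim U_t - \dim (U_t \cap U'). $$
Suppose that $\dim(U_t \cap U') \geq i$ for a proportion at least $\Lambda^{-i}$ of $t \in E'$, where $1 \leq i \leq a$. These $t$ have density at least $e^{-q}\Lambda^{a-i-q}$ in some coset $z'+W'$, so $(a-i,W',z')$ is admissible, contradicting minimality. Hence
$$ \E_{t \in E'} |U_t \cap U'|^j \leq 1 + \sum_{i \geq 1} p^{ij}\Lambda^{-i} = 2. $$

We may thus apply Lemma \ref{spread} in the space $W$, with $d=q$, to the set $E'-z$ and the functions $u(w) \coloneqq \overline{f(y+w)}$, $v(w) \coloneqq f(y+z+w)$, for any $y \in V$. Note that $u(w) v(w+t-z) = \Delta_t f(y+w)$, and that $[\Delta_t f]_{W \cap W_t;j} \geq \delta$. Averaging in $y$ and using Jensen's inequality, we find that
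$$ \E_{t \in E'} F(t) \geq (\delta/4)^{3^j}, \qquad\text{where } F(t) \coloneqq [\Delta_t f]_{W;j+1}. $$
The function $F$ has the form required in Lemma \ref{chang}, with $a_\xi = \E_{h \in W^{j+1}} |\widehat{\Delta_h f}(\xi)|^2$, and $E'$ has density at least $\exp(-O_j(q^3))$ in $V$. We obtain a subspace $W''$ of codimension at most $(q/\delta)^{O_j(1)}$ with
$$[f]_{W'',W,\dots,W} = \E_{t \in W''} F(t) \geq \delta^{O_j(1)}.$$
The subspace $W \cap W''$ has the required properties.
\end{proof}

\begin{corollary}[Sparse sets of biased derivatives]\label{derivs}
Let $r \geq 1$, $q \geq 2$, $0<\delta \leq 1/2$, and $f \colon V \to \D$. If $|\E_x \Delta_t f(x)| \geq \delta$ for a proportion at least $e^{-q}$ of $t \in V^r$, then $[f]_{W;2r-1} \geq \delta^{O_r(1)}$ for some subspace $W$ of codimension at most $(q/\delta)^{O_r(1)}$.
\end{corollary}

\begin{proof}
Suppose first that $r=1$. For at least a quarter of the given $t$, the numbers $F(t) \coloneqq \E_x \Delta_t f(x)$ lie in a common quadrant of $\C$, so their average has modulus at least $\delta/2$. Now apply Lemma \ref{chang} with $a_\xi = |\widehat f(\xi)|^2$.

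If $r \geq 2$, then for a proportion at least $e^{-q}/2$ of $t_r \in V$, the function $\Delta_{t_r} f$ obeys the hypothesis with $r-1$ and $q+1$ in place of $r$ and $q$. Apply the induction hypothesis to each such function, and then Proposition \ref{shift} with $j = 2r-3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sparse}]
By symmetry we may take $i=1$. Let $2 \leq r \leq k$ and $g_1,\dots,g_r \colon V \to \D$, and suppose that $|A(g_1,\dots,g_r)| \geq \delta$ on a set of density $\alpha>0$. Put $b_i \coloneqq c_i-c_r$ and
$$A^t \coloneqq A(\Delta_{b_1t} g_1,\dots,\Delta_{b_{r-1}t} g_{r-1}).$$
We claim that
\begin{equation}\label{cs}
\P_{x,t}\left(|A^t(x)| \geq \delta^2/2\right) \geq \alpha^2\delta^2/2.
\end{equation}
Choose $\nu$ supported on the given set, of modulus $1/\alpha$ there, with $\E_x \nu(x) A(g_1,\dots,g_r)(x) \geq \delta$. Substituting $y = x+c_rh$ gives
$$ \delta \leq \E_y \Big| \E_h \nu(y-c_rh) \prod_{i<r} g_i(y+b_ih) \Big|. $$
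Apply the Cauchy--Schwarz inequality, writing the two copies of $h$ as $h$ and $h+t$, and return to the variable $x$. This gives
$$ \delta^2 \leq \E_{x,t} |\nu(x) \nu(x-c_rt)|\, |A^t(x)|. $$
The weight $|\nu(x)\nu(x-c_rt)|$ has mean $1$ and is at most $\alpha^{-2}$, and $|A^t| \leq 1$. This proves \eqref{cs}.

Starting from \eqref{level}, we apply \eqref{cs} for $r=k,k-1,\dots,2$, each time averaging over the earlier shifts by Jensen's inequality. At the end one function remains, and $A(g) = \E_x g(x)$. The numbers $c_1-c_r$ are non-zero, so after rescaling the shifts we see that $|\E_x \Delta_t f_1(x)| \geq \eps^{O(1)}$ for a proportion at least $(\eps e^{-q})^{O(1)}$ of $t \in V^{k-1}$. Now use Corollary \ref{derivs} with $r=k-1$.
\end{proof}

Let $\kappa(\eps) \coloneqq \exp(-C\log^C(2/\eps))$ if $k>3$, and $\kappa(\eps) \coloneqq \eps^C$ if $k \leq 3$, where $C$ is a sufficiently large constant.

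\begin{corollary}[Correlation with a piecewise polynomial phase]\label{piecewise}
Suppose that $p \geq 2k-3$, and let the hypotheses be as in Theorem \ref{sparse}. For each $i$ there are a subspace $W$ of codimension at most $(q/\eps)^{O(1)}$ and a function $\phi \colon V \to \D$ with $|\E_x f_i(x) \overline{\phi(x)}| \geq \kappa(\eps)$, such that on each coset of $W$ the function $\phi$ is a constant multiple of $e_p(P)$ for some polynomial $P$ (depending on the coset).
\end{corollary}

\begin{proof}
Take $W$ from Theorem \ref{sparse}. On a proportion at least $\eps^{O(1)}$ of its cosets, $f_i$ has $U^{2k-3}$ norm at least $\eps^{O(1)}$. On each of these, let $\phi$ be the phase given by Theorem \ref{inverse}, rotated so that its correlation with $f_i$ is positive. Set $\phi=0$ on the other cosets.
\end{proof}

\section{Polynomial averages along a flag}\label{poly-sec}

In this section $W$ is a vector space with a chain of subspaces $W_{n_-} < \dots < W_{n_+} = W$, each of codimension one in the next. For $n_- < n \leq n_+$, let $\ell_n \in W_n^*$ be a linear form with kernel $W_{n-1}$. A \emph{cell of level $n$} is a coset of $W_n$.

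Let $\K$ be the algebraic closure of $\F_p$, and let $I_\K$ be the affine space over $\K$ obtained from a cell $I$ by extension of scalars. A property holds \emph{generically} if it holds on a non-empty Zariski open set. Given a finite set $\cP$ of polynomials on $W$, a cell $I$ of level $n$, and $\vec x = (x_1,\dots,x_m) \in I_\K^m$, define
$$ \cD_I(\cP,\vec x) \coloneqq \Span_\K \{ \nabla R(z)|_{W_n} : R \in \cP,\ z \text{ in the affine span of } x_1,\dots,x_m \}. $$
Writing $z = x_1 + \sum_{j \geq 2} \tau_j (x_j-x_1)$, we see that $\nabla R(z)|_{W_n}$ is a polynomial in the $\tau_j$ of degree less than $p$. It has at most $m^p$ coefficients, each depending polynomially on $\vec x$, and these coefficients span $\cD_I(\cP,\vec x)$ as $R$ varies. Hence
\begin{equation}\label{dim}
\dim \cD_I(\cP,\vec x) \leq |\cP| m^p,
\end{equation}
and this dimension takes its largest value at generic $\vec x$.

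\begin{definition}[Active cells]
A cell $I$ of level $n>n_-$ is \emph{$m$-active for $\cP$} if $\ell_n \in \cD_I(\cP,\vec x)$ for generic $\vec x \in I_\K^m$.
\end{definition}

An active cell remains active if we enlarge $\cP$ or increase $m$. The important feature of the next bound is that it is linear in $|\cP|$.

\begin{lemma}[Few cells are active]\label{few}
Each point of $W$ lies in at most $|\cP| m^p$ cells that are $m$-active for $\cP$.
\end{lemma}

\begin{proof}
Let $\rho(I) \coloneqq \max_{\vec x} \dim \cD_I(\cP,\vec x)$, and let $I' \subset I$ be cells of levels $n-1$ and $n$. For $\vec x \in (I'_\K)^m$, the space $\cD_{I'}(\cP,\vec x)$ is the image of $\cD_I(\cP,\vec x)$ under restriction to $W_{n-1}$. Thus $\rho(I') \leq \rho(I)$. The restriction map has kernel $\K\ell_n$. So if $I$ is $m$-active, the image of $\cD_I(\cP,\vec x)$ has dimension $\rho(I)-1$ for generic $\vec x \in I_\K^m$. This image is also spanned by vectors depending polynomially on $\vec x$, so it has dimension at most $\rho(I)-1$ for every $\vec x$. Hence $\rho(I') \leq \rho(I)-1$ in this case, and the claim follows from \eqref{dim}.
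\end{proof}

To show that averages change only at active cells, we need to locate the large Fourier coefficients of a polynomial phase.

\begin{lemma}[Large frequencies are spanned by gradients]\label{gradient}
Let $1 \leq d<p$ and $0<\delta \leq 1/2$. There is $s = O(\log^{O(1)}(2/\delta))$ with the following property. Let $R$ be a polynomial of degree at most $d$ on a vector space $Y$, and let $\ell \in Y^*$ obey $|\E_x e_p(R(x)+\ell(x))| \geq \delta$. If $U$ is the span of $s$ independent uniform random vectors in $Y$, then with probability at least $2^{-d}$,
$$ \ell \in \Span_{\F_p} \{ \nabla R(z) : z \in U \}. $$
\end{lemma}

\begin{proof}
If $d=1$ then $R+\ell$ is constant, so $\ell = -\nabla R(0)$. Now let $d \geq 2$, and suppose that the claim holds for $d-1$. Put $\tilde R \coloneqq R+\ell$ and $\beta \coloneqq \E_x e_p(\tilde R(x))$. For $u \in Y^{s_0}$, define
$$ Z_u(x) \coloneqq \E_{a \in \F_p^{s_0} \setminus \{0\}} e_p(\tilde R(x + a \cdot u)). $$
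Fix $x$ and let $u$ be random. The points $x + a \cdot u$ are uniformly distributed, and two of them are independent unless the corresponding $a$ are proportional. So $Z_u(x)$ has mean $\beta$ and variance at most $p^{1-s_0}$. Call $x$ \emph{good for $u$} if
$$ |Z_u(bx) - \beta| \leq \frac{|\beta|}{2p} \quad \text{for all } b \in \F_p. $$
By Chebyshev's inequality we can choose $s_0 = O(\log(2/\delta))$ so that each $x$ is good with probability at least $7/8$. Then for at least half of all $u$, at least three quarters of the $x$ are good. Fix such a $u$.

Let $\cQ$ be the space of polynomials on $Y$ spanned by the linear form $\nabla R(0)$ and the functions
$$ x \mapsto R(bx + a \cdot u) - R(bx), \qquad a \in \F_p^{s_0},\ b \in \F_p. $$
These have degree at most $d-1$ in $x$ and at most $d$ in $a$, so $\dim \cQ \leq p(s_0+1)^d+1$.

Suppose that $x,x'$ are good and that $Q(x)=Q(x')$ for all $Q \in \cQ$. Then for each $b$ there is a number $\zeta_b$ with $Z_u(bx) = e_p(\tilde R(bx)) \zeta_b$ and $Z_u(bx') = e_p(\tilde R(bx')) \zeta_b$. By goodness $|\zeta_b| \geq |\beta|/2$, and hence
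$$|e_p(\tilde R(bx)) - e_p(\tilde R(bx'))| \leq 2/p.$$
Distinct $p$-th roots of unity are at distance at least $4/p$, so $\tilde R(bx) = \tilde R(bx')$ for all $b \in \F_p$. Both sides are polynomials in $b$ of degree less than $p$. Comparing their linear coefficients and recalling that $\nabla R(0) \in \cQ$, we find that $\ell(x) = \ell(x')$.

Let $\iota(x) \in \cQ^*$ denote evaluation at $x$. We have shown that there is a function $\Gamma \colon \cQ^* \to \F_p$ with $\ell(x) = \Gamma(\iota(x))$ for all good $x$. Thus $|\E_x e_p(\ell(x) - \Gamma(\iota(x)))| \geq 1/2$. Expanding $e_p(-\Gamma)$ in characters of $\cQ^*$, we find $Q \in \cQ$ with
$$ |\E_x e_p(Q(x)+\ell(x))| \geq \frac{1}{2|\cQ|} \geq \exp\left(-O(\log^{O(1)}(2/\delta))\right). $$
Let $U'$ be spanned by $O(\log^{O(1)}(2/\delta))$ further random vectors. By the induction hypothesis, with probability at least $2^{1-d}$ the form $\ell$ is a linear combination of the $\nabla Q(z)$ with $z \in U'$. Each $\nabla Q(z)$ is in turn a linear combination of the forms $\nabla R(bz+a \cdot u)$, where $a \in \F_p^{s_0}$ and $b \in \F_p$. This closes the induction.
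\end{proof}

For the rest of this section, let $P \colon W \to \F_p^D$ be a map whose components form a set $\cP$ of polynomials, where $D \geq 1$. Let $G \colon (\F_p^D)^k \to \D$ be any function, and put
\begin{equation}\label{B-def}
B_n(w) \coloneqq \E_{t \in W_n} G(P(w+c_1t),\dots,P(w+c_kt)).
\end{equation}

\begin{proposition}[Averages change only at active cells]\label{active}
For each integer $r \geq 1$ there is $m(D,r) \leq (D+r)^{O(1)}$ such that every cell $I$ of level $n>n_-$ with $\E_{w \in I} |B_n(w)-B_{n-1}(w)| \geq 2^{-r}$ is $m(D,r)$-active for $\cP$.
\end{proposition}

\begin{proof}
We have
$$ B_{n-1}(w) - B_n(w) = \sum_{b \in \F_p \setminus \{0\}} \E_{t \in W_n} G(P(w+c_1t),\dots,P(w+c_kt)) e_p(b\ell_n(t)). $$
Expand $G$ in characters, and put $\delta \coloneqq 2^{-r}p^{-kD-1}$. We find $b \neq 0$ and $\lambda_1,\dots,\lambda_k \in \F_p^D$ such that the polynomials $R_w(t) \coloneqq \sum_i \lambda_i \cdot P(w+c_it)$ on $W_n$ obey
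$$ |\E_{t \in W_n} e_p(R_w(t) + b\ell_n(t))| \geq \delta/2 $$
for a proportion at least $\delta/2$ of $w \in I$. Apply Lemma \ref{gradient} to each of these $R_w$. We obtain $s \leq (D+r)^{O(1)}$ such that, for a proportion at least $2^{-p}\delta$ of the pairs $(w,u) \in I \times W_n^s$,
$$ \ell_n \in \Span_{\F_p} \{ \nabla R(w+a \cdot u)|_{W_n} : R \in \cP,\ a \in \F_p^s \}. $$
By \eqref{dim}, this span has dimension at most $D' \coloneqq D(s+1)^p$, so $\ell_n$ is a combination of $D'$ of the listed forms. There are at most $(Dp^{s+1})^{D'}$ ways to choose the corresponding $R$, $a$ and coefficients. Hence there is one fixed combination
$$ Z(w,u) = \sum_{j=1}^{D'} \mu_j \nabla R_j(w + a_j \cdot u)|_{W_n} $$
that equals $\ell_n$ for a proportion at least $\exp(-(D+r)^{O(1)})$ of the pairs $(w,u)$.

View $Z$ as a polynomial map of degree less than $p$ in the variable $\vec y = (w,w+u_1,\dots,w+u_s) \in I_\K^{s+1}$. By Lemma \ref{points}, there is $v \leq (D+r)^{O(1)}$ such that the affine span of generic points $\vec y^{(0)},\dots,\vec y^{(v)} \in I_\K^{s+1}$ contains a solution $\vec y$ of $Z(\vec y) = \ell_n$. Let $\vec x$ be the list of all $m \coloneqq (v+1)(s+1)$ coordinates of the $\vec y^{(j)}$. Every coordinate of $\vec y$ lies in the affine span of $\vec x$, so $\ell_n = Z(\vec y) \in \cD_I(\cP,\vec x)$. Thus $I$ is $m$-active.
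\end{proof}

\begin{corollary}[Total change at inactive cells]\label{inactive}
For $0<\eta \leq 1/2$ there is $m \leq (D/\eta)^{O(1)}$, depending only on $p$, $D$ and $\eta$, such that
$$ \E_{w \in W} \sum_{n:\ w+W_n \text{ is not $m$-active for } \cP} |B_n(w)-B_{n-1}(w)| \leq \eta. $$
\end{corollary}

\begin{proof}
For a cell $I$ of level $n>n_-$, let $\delta(I) \coloneqq \E_{w \in I}|B_n(w)-B_{n-1}(w)|$. The left-hand side is the average over $w$ of the sum of $\delta(I)$ over the inactive cells $I$ containing $w$. Take $m = m(D,r_0)$, so that these cells have $\delta(I) < 2^{-r_0}$. By Proposition \ref{active} and Lemma \ref{few}, at most $(D+r)^{O(1)}$ cells containing $w$ have $\delta(I) \geq 2^{-r-1}$. The sum is therefore at most $\sum_{r \geq r_0} 2^{-r} (D+r)^{O(1)}$, which is at most $\eta$ for a suitable $r_0 = O(\log(D/\eta))$.
\end{proof}

\section{Stopping times for piecewise polynomial functions}\label{stop-sec}

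We begin with the sampling lemma. In the application, $H$ will index the cosets of a subspace, $J$ will be an interval of scales, and $\cL_J$ will consist of the progressions of cosets that are active at some scale in $J$.

\begin{lemma}[Sampling lemma]\label{sampling}
Let $H$ be a vector space, and let $(\cL_J)_J$ be a finite family of subsets of $H \times H$. Say that a set $S \subset H$ \emph{detects} $J$ if there is $(y,h) \in \cL_J$ with $y+c_ih \in S$ for all $1 \leq i \leq k$. Suppose that every $S$ detects at most $B|S|$ indices $J$. Let $0<\lambda \leq 1$, and let $\delta_J$ be the density in $H$ of
$$ Y_J \coloneqq \{ y \in H : \P_h( (y,h) \in \cL_J ) \geq \lambda \}. $$
Then for every power $M$ of $p$ with $\lambda M \geq 16p$,
$$ \sum_J \min(\delta_J, 1/M) = O\left( B (\lambda M)^{-1/k} \right). $$
\end{lemma}

\begin{proof}
Let $H_0$ be a vector space of cardinality $M$. Let $\Theta \subset H_0$ contain one generator of each one-dimensional subspace, so that $\lambda|\Theta| \geq \lambda M/p \geq 16$. Choose $y_0 \in H$ and a linear map $\varphi \colon H_0 \to H$ uniformly and independently, and put $\psi(a) \coloneqq y_0+\varphi(a)$. Independently of these, let $S_0 \subset H_0$ contain each point independently with probability $\sigma \coloneqq (2/(\lambda|\Theta|))^{1/k}$. Set $S \coloneqq \psi(S_0)$.

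Fix $J$ with $\delta_J>0$. For $a \in H_0$, let $F_a$ be the event that $\psi(a) \in Y_J$ and that $(\psi(a),\varphi(b)) \in \cL_J$ for at least $\lambda|\Theta|/2$ elements $b \in \Theta$. Conditionally on $\psi(a)$, the vectors $\varphi(b)$ with $b \in \Theta$ are uniform and pairwise independent. So Chebyshev's inequality gives $\delta_J/2 \leq \P(F_a) \leq \delta_J$. For $a \neq a'$ the points $\psi(a),\psi(a')$ are independent, so $\P(F_a \cap F_{a'}) \leq \delta_J^2$. By the second moment method,
$$ \P\Big( \bigcup_a F_a \Big) \geq \frac{(M\delta_J/2)^2}{M\delta_J + M^2\delta_J^2} \geq \frac18 \min(1,M\delta_J). $$

Now fix $\psi$ for which some $F_a$ holds. The $k$-element sets $\{a+c_1b,\dots,a+c_kb\}$ with $b \in \Theta$ are disjoint. So with probability at least $1-(1-\sigma^k)^{\lambda|\Theta|/2} \geq 1/2$, the set $S_0$ contains one of them with $(\psi(a),\varphi(b)) \in \cL_J$. In that case $S$ detects $J$. Summing over $J$, we conclude that
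$$ \frac1{16} \sum_J \min(1,M\delta_J) \leq B\, \E|S| \leq B\sigma M, $$
and the claim follows.
\end{proof}

We return to the flag $V_0 < \dots < V_N = V$. Unless stated otherwise, a \emph{cell of level $n$} is now a coset of $V_n$. The values of $A_n(f)$ on such a cell depend only on the restriction of $f$ to that cell.

\begin{definition}[Stopping families and complexity]
Let $I$ be a cell of level $n_0$.
\begin{itemize}
\item[(i)] A \emph{stopping family} on $I$ is a collection $\cS$ of cells contained in $I$, with $I \in \cS$. Its \emph{depth} is the largest number of its members that share a point. For $x \in I$ and $n \leq n_0$, let $\tau_\cS(n,x)$ be the least $n' \geq n$ with $x+V_{n'} \in \cS$. For a sequence $a = (a_n)_{n \leq n_0}$ of functions on $I$, put
$$ \osc_\cS(a)(x) \coloneqq \max_{n \leq n_0} |a_n(x) - a_{\tau_\cS(n,x)}(x)|. $$
\item[(ii)] A tuple $g = (g_1,\dots,g_k)$ of functions from $I$ to $\D$ has \emph{complexity at most $D$} if there is a subspace $W$ of codimension at most $D$ in $V_{n_0}$ such that, on each coset of $W$ in $I$, all the $g_i$ are functions of a single list of at most $D$ polynomials (depending on the coset).
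\end{itemize}
\end{definition}

\begin{proposition}[Stopping times for structured functions]\label{stopping}
Let $D \geq 1$ and $0 < \eta \leq 1/2$, and let $g$ be a tuple of complexity at most $D$ on a cell $I$. Then there is a stopping family $\cS$ on $I$, of depth at most $(D/\eta)^{O(1)}$, such that
$$ \E_{x \in I} \osc_\cS\big( (A_n(g))_n \big)(x) \leq \eta. $$
\end{proposition}

\begin{proof}
Let $W$ be the subspace in the definition of complexity, and put $W_n \coloneqq W \cap V_n$. The quantity $\dim V_n/W_n$ is non-decreasing in $n$ and at most $D$, so the levels split into at most $D+1$ ranges on which it is constant. We place in $\cS$ every cell in $I$ whose level is the top of a range. After dividing $\eta$ by $D+1$, it suffices to treat the levels in one range $[n_-,n_+]$, inside one cell of level $n_+$. By translating, we may take this cell to be $V_{n_+}$.

Let $H$ be a complement of $W_{n_-}$ in $V_{n_-}$. Then $V_n = H \oplus W_n$ throughout the range, and $W_{n_-} < \dots < W_{n_+}$ is a chain as in Section \ref{poly-sec}. Write points as $(y,w)$ with $y \in H$ and $w \in W_{n_+}$, so that the cells of level $n$ are the sets $H \times (w+W_n)$. For each $y$, the $g_i(y,\cdot)$ are functions of a set $\cP_y$ of at most $D$ polynomials on $W_{n_+}$. We have
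$$ A_n(g)(y,w) = \E_{h \in H} B_n^{y,h}(w), \qquad B_n^{y,h}(w) \coloneqq \E_{t \in W_n} \prod_{i=1}^k g_i(y+c_ih, w+c_it). $$
Each $B^{y,h}_n$ has the form \eqref{B-def}, with the set $\cP^{y,h} \coloneqq \bigcup_i \cP_{y+c_ih}$ of at most $kD$ polynomials.

Let $m \leq (D/\eta)^{O(1)}$ be given by Corollary \ref{inactive} with parameters $kD$ and $\eta/3$. Say that $n \in (n_-,n_+]$ is \emph{active for $(y,h,w)$} if $w+W_n$ is $m$-active for $\cP^{y,h}$. Then the quantity
$$ \mathrm{Err}(y,w) \coloneqq \E_{h \in H} \sum_{n \text{ not active for } (y,h,w)} |B_n^{y,h}(w) - B_{n-1}^{y,h}(w)| $$
has mean at most $\eta/3$.

Fix $w$. For a set $J$ of levels, let $\cL_J$ be the set of pairs $(y,h)$ such that some $n \in J$ is active for $(y,h,w)$. Define $Y_J = Y_J(w)$ and $\delta_J = \delta_J(w)$ as in Lemma \ref{sampling}, with $\lambda \coloneqq \eta/6$. If $S \subset H$ detects $J$, then for some $n \in J$ the coset $w+W_n$ is $m$-active for $\bigcup_{y \in S} \cP_y$. By Lemma \ref{few} there are at most $Dm^p|S|$ such $n$. Hence Lemma \ref{sampling} applies, with $B = Dm^p$, to any family of disjoint sets $J$. We can therefore fix $M \leq (D/\eta)^{O(1)}$, independent of $w$, such that
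\begin{equation}\label{disjoint}
\sum_J \min(\delta_J(w),1/M) \leq \eta/6
\end{equation}
for every family of disjoint sets $J$.

Define levels $n_1(w) > n_2(w) > \dots$ as follows. Put $n_1 \coloneqq n_+$. Given $n_j$, let $n_{j+1}$ be the largest $n \in [n_-,n_j)$ with $\delta_{(n,n_j]}(w) > 1/M$, and stop if there is none. Whether $n$ is one of these levels depends only on $w+W_n$. So the cells $H \times (w+W_{n_j(w)})$ form a stopping family, and those that contain $(y,w)$ have levels exactly $n_1(w),n_2(w),\dots$. By \eqref{disjoint} applied to the intervals $(n_{j+1},n_j]$, the depth is at most $M+1$.

Now put $J_j \coloneqq (n_{j+1}+1,n_j]$, except that $J_j \coloneqq (n_-,n_j]$ for the last $j$. These intervals are disjoint, and $\delta_{J_j}(w) \leq 1/M$ by construction. So by \eqref{disjoint}, the set $Y(w) \coloneqq \bigcup_j Y_{J_j}(w)$ has density at most $\eta/6$ in $H$.

Let $y \notin Y(w)$, and let $n$ be a level in the range whose stopping time at $(y,w)$ is $n_j$. Then $(n,n_j] \subset J_j$. Thus, for all but a proportion $\lambda$ of $h$, no level in $(n,n_j]$ is active for $(y,h,w)$. Consequently
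$$ |A_n(g)(y,w) - A_{n_j}(g)(y,w)| \leq 2\lambda + \mathrm{Err}(y,w). $$
For $y \in Y(w)$ we bound the left-hand side by $2$. The mean oscillation is therefore at most $2\lambda + \eta/3 + 2\eta/6 = \eta$.
\end{proof}

\section{Proof of the fluctuation bound}\label{final-sec}

Throughout this section we assume that $p \geq 2k-3$, and we fix $f_1,\dots,f_k \colon V \to \D$.

\subsection{Constructing the approximations}

\begin{proposition}[Approximation with few stopping times]\label{approx}
Let $q \geq 2$ and $0<\eps \leq 1/2$. There exist functions $a_0,\dots,a_N \colon V \to \D$, a stopping family $\cS$ on $V$ of depth at most $(q/\kappa(\eps))^{O(1)}$, and a set $\Omega \subset V$ of density at most $\eps$, with the following properties.
\begin{itemize}
\item[(i)] For every $n$ and every cell $I$ of level $n$,
$$ \P_{x \in I}\left( |A_n(f)(x) - a_n(x)| > \eps \right) \leq e^{-q}. $$
\item[(ii)] $\osc_\cS(a)(x) \leq \eps$ for all $x \notin \Omega$.
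\end{itemize}
\end{proposition}

\begin{proof}
Working downwards from level $N$, we attach to each cell $I$ a partition of $I$ and a tuple $g^I$ of functions from $I$ to $\D$ that are constant on its atoms. On a cell $I$ of level $n$ we will set $a_n \coloneqq A_n(g^I)$. On $V$ we start with the trivial partition and $g^V=0$. On any other cell we start with the restriction of the data attached to the cell one level above it.

Suppose that (i) fails on a cell $I$ of level $n$ for the current tuple $g = g^I$. By multilinearity, there is an $i$ such that
$$ \left| A_n\big(g_1,\dots,g_{i-1},\tfrac12(f_i-g_i),f_{i+1},\dots,f_k\big) \right| \geq \frac{\eps}{2k} $$
on a proportion at least $e^{-q}/k$ of $I$. Identify $I$ with $V_n$ by a translation and apply Corollary \ref{piecewise}. We obtain a subspace $W'$ of codimension at most $D_0 \coloneqq (q/\eps)^{O(1)}$ in $V_n$, and a piecewise polynomial phase $\phi$ with
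$$|\E_{x \in I} (f_i-g_i)(x) \overline{\phi(x)}| \geq \kappa_0 \coloneqq \kappa(\eps/2k) \geq \kappa(\eps)^{O(1)}.$$
We then perform a \emph{refinement}. We subdivide the partition of $I$ by the cosets of $W'$ and, within each coset, by the level sets of the polynomial defining $\phi$. We replace every $g_{i'}$ by the conditional expectation of $f_{i'}$ on the new partition. Both $\phi$ and the old $g_{i'}$ are constant on the new atoms, so the quantity
$$ \sum_{i'=1}^k \E_{x \in I} |f_{i'}(x)-g_{i'}(x)|^2 $$
decreases by at least $\kappa_0^2$. After finitely many refinements, (i) holds on $I$.

The average of the last display over the cells of a given level starts at a value of at most $k$, and it is unchanged when we pass to the next level. So if $r(x)$ is the total number of refinements performed at cells containing $x$, then $\E_x r(x) \leq k/\kappa_0^2$. Put $D_1 \coloneqq \lceil 2k/(\eps\kappa_0^2) \rceil$. Then $\Omega_1 \coloneqq \{ x : r(x) > D_1 \}$ has density at most $\eps/2$.

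Call a cell $I$ a \emph{root} if $I=V$ or a refinement was performed at $I$, and if in addition at most $D_1$ refinements in total were performed at cells containing $I$. Since $\Omega_1 \neq V$, the cell $V$ is a root. Each point lies in at most $D_1+1$ roots, and for each root $I$ the tuple $g^I$ has complexity at most $D_0D_1$. Let $\cS_I$ be the stopping family given by Proposition \ref{stopping} for $g^I$, with $\eta \coloneqq \eps^2/(2D_1+2)$. Let $\cS$ consist of those cells $I'$ that belong to $\cS_I$, where $I$ is the smallest root containing $I'$. The depth of $\cS$ is at most $(D_1+1)(D_0D_1/\eta)^{O(1)}$, which is of the required size.

Let $x \notin \Omega_1$ and $0 \leq n \leq N$, and let $I$ be the smallest root containing $x+V_n$. No refinement was performed at a cell that contains $x+V_n$ and is strictly contained in $I$. Hence $a_{n'}(x) = A_{n'}(g^I)(x)$ for all $n'$ between $n$ and the level of $I$. Also $\tau_\cS(n,x) = \tau_{\cS_I}(n,x)$. It follows that
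$$ \osc_\cS(a)(x) \leq \sum_{\text{roots } I \ni x} \osc_{\cS_I}\big((A_n(g^I))_n\big)(x). $$
The right-hand side has mean at most $(D_1+1)\eta = \eps^2/2$ over $x \in V$. So it exceeds $\eps$ only on a set $\Omega_2$ of density at most $\eps/2$. Take $\Omega \coloneqq \Omega_1 \cup \Omega_2$.
\end{proof}

\subsection{Concluding the argument}

For each $l \geq 1$, apply Proposition \ref{approx} with $2^{-l}$ in place of $\eps$ and with $q = q_l \coloneqq 2^l$. Call the resulting objects $a^l$, $\cS_l$, $\Omega_l$. The depth of $\cS_l$ is at most $K_l$, where $K_l \coloneqq \exp(C l^C)$ for a suitable constant $C$. If $k \leq 3$, we can take $K_l \coloneqq 2^{Cl}$.

Let $\Omega'_l$ be the set of $x$ for which there is a level $n$ with $x+V_n \in \cS_l \cup \cS_{l+1}$ such that
$$ |A_n(f)(x) - a_n^l(x)| > 2^{-l} \quad\text{or}\quad |A_n(f)(x) - a_n^{l+1}(x)| > 2^{-l-1}. $$
The cells of $\cS_l \cup \cS_{l+1}$ have total cardinality at most $2K_{l+1}|V|$. By property (i), the density of $\Omega'_l$ is at most
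\begin{equation}\label{union}
4K_{l+1} e^{-q_l} \leq 2^{-l},
\end{equation}
where the inequality holds for all $l \geq l_0$, for some $l_0 = O(1)$.

Let $\eps$ be as in Theorem \ref{fluct}, and let $L$ be the least integer with $L \geq l_0$ and $22 \cdot 2^{-L} \leq \eps$. The set $\bigcup_{l \geq L} (\Omega_l \cup \Omega'_l)$ has density at most $4 \cdot 2^{-L} \leq \eps$. Fix $x$ outside this set.

Let $l \geq L$ and $0 \leq n \leq N$, and let $n' \geq n$ be least with $x+V_{n'} \in \cS_l \cup \cS_{l+1}$. Then $n$ and $n'$ have the same stopping time for $\cS_l$, and likewise for $\cS_{l+1}$. Property (ii) gives
$$ |a_n^l(x) - a_{n'}^l(x)| \leq 2 \cdot 2^{-l}, \qquad |a_n^{l+1}(x) - a_{n'}^{l+1}(x)| \leq 2^{-l}. $$
Since $x \notin \Omega'_l$, we also have $|a_{n'}^l(x) - a_{n'}^{l+1}(x)| \leq 2 \cdot 2^{-l}$. Therefore
$$ |a_n^l(x) - a_n^{l+1}(x)| \leq 5 \cdot 2^{-l}. $$
Once $e^{-q_l} < 1/|V|$, property (i) allows no exceptional points, so $a_n^l(x) \to A_n(f)(x)$ as $l \to \infty$. Summing over $l \geq L$ and using (ii) once more, we arrive at
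$$ \left| A_n(f)(x) - a^L_{\tau_{\cS_L}(n,x)}(x) \right| \leq 11 \cdot 2^{-L} \qquad \text{for all } 0 \leq n \leq N. $$

The function $n \mapsto \tau_{\cS_L}(n,x)$ is non-decreasing and takes at most $K_L$ values. So $\{0,\dots,N\}$ splits into at most $K_L$ intervals, on each of which $A_n(f)(x)$ varies by at most $\eps$. Every $\eps$-fluctuation must cross a boundary between two of these intervals, and so there are fewer than $K_L$ of them. Since $L = O(\log(2/\eps))$, this proves Theorem \ref{fluct}. \qed

\begin{remark}\label{weaker}
The size of $\kappa$ enters only in \eqref{union} and in the final bound. Suppose that we use the inverse theorem of \cite{gm} instead of Theorem \ref{inverse}. Then $1/\kappa(\eps) \leq \exp^{(t)}(1/\eps)$ for some $t = O(1)$, where $\exp^{(t)}$ is the $t$-fold iterated exponential. Taking $q_l \coloneqq \exp^{(t+1)}(2^l)$, we have $\log K_{l+1} = O(\exp^{(t)}(2^{l+2}))$, so \eqref{union} still holds for large $l$. We obtain Theorem \ref{fluct} with a weaker bound that is still independent of $N$, and this suffices for Theorem \ref{main}.
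\end{remark}

\appendix

\section{Zero sets with many rational points}

We record the standard fact from algebraic geometry that was used in Proposition \ref{active}; compare \cite{cm}.

\begin{lemma}[Dense zero sets meet generic subspaces]\label{points}
Let $Y \subset \K^M$ be the common zero set of a family of polynomials of degree at most $p-1$. Suppose that $|Y \cap \F_p^M| \geq \gamma p^M$ with $\gamma>0$. If $v$ is an integer with $v \geq \log(1/\gamma)/\log(p/(p-1))$, then the affine span of a generic $(v+1)$-tuple of points of $\K^M$ meets $Y$.
\end{lemma}

\begin{proof}
Let $c \coloneqq M - \dim Y$. An irreducible variety of codimension less than $c$ is not contained in $Y$, so a generic $\K$-linear combination of the defining polynomials does not vanish identically on it. Hence $c$ successively chosen generic combinations cut out a set $Y' \supset Y$ of pure dimension $M-c$. By B\'ezout's inequality, the degrees of its components sum to at most $(p-1)^c$.

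An irreducible variety of dimension $j$ and degree $\Delta$ contains at most $\Delta p^j$ points of $\F_p^M$. Indeed, if $j>0$, slice it by the $p$ rational level sets of a non-constant coordinate and induct on $j$. Thus $\gamma \leq ((p-1)/p)^c$, and so $c \leq v$.

Finally, the projective closure of a component of $Y$ of dimension $M-c$ meets every projective subspace of dimension $c$. Its part at infinity has dimension less than $M-c$, and so misses a generic such subspace. Therefore the affine span of $c+1$ generic points already meets $Y$.
\end{proof}

\section{Deducing pointwise convergence from the fluctuation bound}\label{transfer-app}

We prove Theorem \ref{main} using Calder\'on's transference principle \cite{calderon}. There is nothing to prove if the $\Phi_n$ are eventually constant. Otherwise, we discard repetitions and insert intermediate subgroups, so that the $\Phi_n$ form a subsequence of a flag $V_0 < V_1 < \dots$ with $\dim V_n = n$. It suffices to prove that the averages
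$$ \mathbf{A}_n(x) \coloneqq \E_{h \in V_n} \prod_{i=1}^k f_i(T^{c_ih}x) $$
converge almost everywhere.

Suppose first that the $f_i$ take values in $\D$. Let $0<\eps \leq 1/2$, and let $K$ be the bound in Theorem \ref{fluct}. Fix $N$, and for $x \in X$ define $f_{i,x} \colon V_N \to \D$ by $f_{i,x}(v) \coloneqq f_i(T^vx)$. For almost every $x$ we have
$$ A_n(f_{1,x},\dots,f_{k,x})(v) = \mathbf{A}_n(T^vx) \qquad \text{for all } n \leq N,\ v \in V_N. $$
Apply Theorem \ref{fluct} and integrate in $x$. Since $\mu$ is invariant, the set of $x$ for which $(\mathbf{A}_n(x))_{n \leq N}$ has more than $K$ $\eps$-fluctuations has measure at most $\eps$. These sets increase with $N$, so the same bound holds for the whole sequence. In particular,
$$ \mu\Big( \Big\{ x : \limsup_{n,n' \to \infty} |\mathbf{A}_n(x) - \mathbf{A}_{n'}(x)| > \eps \Big\} \Big) \leq \eps. $$
Letting $\eps \to 0$, we obtain almost everywhere convergence for bounded functions.

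Now let $f_i \in L^k(X)$, and let $\mathcal{I}_n$ be the $\sigma$-algebra of $V_n$-invariant sets. By H\"older's inequality,
$$ \sup_n |\mathbf{A}_n| \leq \prod_{i=1}^k \Big( \sup_n \E\big(|f_i|^k \,\big|\, \mathcal{I}_n\big) \Big)^{1/k}. $$
By Doob's weak type inequality, each factor is finite almost everywhere, and tends to zero in measure as $\|f_i\|_{L^k} \to 0$. Replace each $f_i$ by its truncation $f_i 1_{|f_i| \leq R}$. By multilinearity, the resulting change in the averages, maximized over $n$, tends to zero in measure as $R \to \infty$. The general case therefore follows from the bounded one. \qed

\end{document}
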